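\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ve}{\varepsilon}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Index}{\operatorname{Index}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{The local picture theorem at almost every point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe closed embedded minimal surfaces of large genus in a closed Riemannian three-manifold near almost every point, points being weighted by curvature. Suppose that the genus grows faster than the area, or just that it grows and the Ricci curvature is positive. Then the blow-ups at almost every point subconverge smoothly, with multiplicity one, to properly embedded nonflat minimal surfaces in $\R^3$. No upper bound on the genus, area or index is assumed. In particular, every such sequence has a subsequential Benjamini--Schramm limit, which is a random properly embedded minimal surface.
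\end{abstract}

\section{Introduction.}

This paper studies what an embedded minimal surface of large genus in a closed Riemannian three-manifold $N$ looks like near most of its points. Blowing up such surfaces at arbitrary points can produce limits with multiplicity, laminations, and singular sets. We will show that all of this behavior accounts for a negligible part of the curvature. At the remaining points the limit is a classical object, a properly embedded minimal surface in $\R^3$.

In what follows, $M$ is a closed embedded minimal surface in $N$, possibly disconnected or one-sided, with second fundamental form $A$. We set
\[
\rho=(1+|A|^2)^{1/2},\qquad r=1/\rho,\qquad d\mu=\rho^2\,d\Area,\qquad |\mu|=\mu(M).
\]
The {\it picture} of $M$ at $x\in M$ is the closed set $M(x)\subset\R^3$ obtained by writing $M$ in normal coordinates centered at $x$, on a ball of fixed small radius, and multiplying by $\rho(x)$. It is defined up to an orthogonal transformation. Let $\mathcal P$ be the space of connected, properly embedded minimal surfaces $\Sigma\subset\R^3$ with $\vec0\in\Sigma$ and $|A_\Sigma|(\vec0)=1$, under smooth convergence with multiplicity one on compact sets.

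We consider sequences $\{M_n\}_n$ for which one of the following conditions holds.
\begin{description}
\item[(H1)] $-\chi(M_n)/\Area(M_n)\to\infty$.
\item[(H2)] $N$ has positive Ricci curvature and $-\chi(M_n)\to\infty$.
\end{description}

\begin{theorem}[Local Picture at Almost Every Point]\label{main}
Given $N$ and $\ve>0$, there exist $c>0$ and a compact set $\mathcal K_\ve\subset\mathcal P$ with the following property. If $\{M_n\}_n$ satisfies {\rm(H1)} or {\rm(H2)}, then for $n$ large there are Borel sets $G_n\subset M_n$ such that:
\begin{description}
\item[{\it 1.}] $\mu(M_n-G_n)\le\ve\,\mu(M_n)$.
\item[{\it 2.}] $|A|\ge c\,|\chi(M_n)|^{1/3}$ on $G_n$.
\item[{\it 3.}] For any choice of points $x_n\in G_n$, every subsequence of $\{M_n(x_n)\}_n$ has a subsequence that converges smoothly on compact subsets of $\R^3$, with multiplicity one, to a surface in $\mathcal K_\ve$.
\end{description}
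\end{theorem}

Item~3 concerns all of $M_n$ near $x_n$, not only the component through $x_n$. The theorem covers every sequence of embedded minimal surfaces in the round three-sphere whose genus diverges. It also covers the min-max surfaces of Chodosh and Mantoulidis \cite{cma} in generic metrics, which satisfy (H1). In Corollary~\ref{law} we restate it as the existence of a limit probability measure on $\mathcal P$. Almost surely, the limit surface has finite total curvature, is a helicoid, is a Riemann minimal example, or has infinite genus.

The closest earlier results are the local picture theorems of Meeks, P\'erez and Ros on the scale of curvature \cite{dyn} and on the scale of topology \cite{lpt}. They require no bounds, but they apply at specially chosen extremal points, which need not represent any definite part of the surface. Descriptions of the whole surface are known under a bound on the genus, by Choi and Schoen \cite{cs} and by Colding and Minicozzi \cite{cm4,cm5}. They are also known under a bound on the index, by Chodosh, Ketover and Maximo \cite{ckm} and by Buzano and Sharp \cite{bus}. Theorem~\ref{main} treats the opposite regime.

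The idea of looking at a random point is due to Benjamini and Schramm \cite{bs}, and Lemma~\ref{magic} is a version of their counting lemma (see also \cite{bc}). Song has used their notion of convergence for minimal surfaces in high-dimensional spheres \cite{so2}, and has used counting arguments across scales for surfaces of bounded area \cite{so1}. Our Lemma~\ref{koebe} combines Zalcman's rescaling \cite{za} with a principle of Colding and Minicozzi \cite{cm1}: the separation of an embedded multivalued graph cannot change sign. The other main tools are the removable singularity theorem for laminations \cite{rem} and the separator theorem of Miller, Teng, Thurston and Vavasis \cite{mttv}.

The paper is organized as follows. Section~\ref{s2} fixes notation and collects known results. In Section~\ref{s3} we develop the notion of an isolated sheet and show that almost all of $\mu$ lies on isolated sheets. Section~\ref{s4} contains the proof of Theorem~\ref{main}, and Section~\ref{s5} contains applications.

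\section{Preliminaries.}\label{s2}

We fix an isometric embedding $N\subset\R^m$ and write $B(x,\ell)$ for Euclidean balls. Constants $C,c$ depend only on $N$ and on the parameters shown. If $g$ is the induced metric on $M$, then $\wh g=\rho^2g$ has area measure $\mu$. A hat indicates that a ball, distance or operator refers to $\wh g$. Dirichlet energy is conformally invariant, and we write it as $\int|\nabla f|^2$.

By Gauss--Bonnet, $-\chi(M)\le C|\mu|$. Define
\[
\omega(M)=|\mu|\ \text{ if }\Ric_N>0,\qquad\omega(M)=|\mu|/\Area(M)\ \text{ otherwise}.
\]
Areas of closed minimal surfaces in $N$ are bounded below. Hence (H1) and (H2) each imply $\omega(M_n)\to\infty$, and this implies $\mu(M_n)\to\infty$.

We will use the following results. The first three concern embedded minimal surfaces in metrics that converge smoothly to the flat metric of $\R^3$.
\begin{description}
\item[(R1)] There is $\ve_0>0$ such that $\int|A|^2\le\ve_0$ in a ball bounds the curvature in the half ball \cite{cs}. Surfaces with locally bounded curvature in an open set subconverge there to a minimal lamination \cite[Appendix~B]{cm4}.
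\item[(R2)] Surfaces with locally bounded area and total curvature subconverge, with finite multiplicity, to a properly embedded minimal surface. The convergence is smooth off a locally finite set \cite{cs,wh}. If the multiplicity is one, then it is smooth everywhere \cite{al}.
\item[(R3)] Let $S\subset\R^3$ be closed and countable. Suppose that the surfaces converge on $\R^3-S$, with locally bounded curvature, to a lamination. If their areas are unbounded in every neighborhood of a point $y\notin S$, then the closure of the leaf through $y$ is a plane.
\item[(R4)] Given $j$ balls in $\R^m$, no point being in more than $k$ of them, there is a sphere that meets at most $C(m,k)j^{1-1/m}$ of the balls and has at most $\frac{m+1}{m+2}j$ of them on each side \cite{mttv}. By iteration, for every $J$ one can delete $C(m,k)jJ^{-1/m}$ balls so that each component of the union of the others consists of at most $J$ balls.
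\end{description}
Statement (R3) is a standard combination of results. If the leaf is a limit leaf, then its two-sided cover is stable \cite{lim}. If not, then over each compact domain of that cover the nearby sheets are finitely many ordered graphs. There are at least two of them along a subsequence, and their normalized difference converges to a positive Jacobi function. So the cover is again stable. The closure of such a leaf extends across $S$ to a lamination with stable leaves \cite[Corollary~7.1]{rem}, and these leaves are planes \cite{fs}.

\begin{lemma}\label{simons}
$\wh\Delta\log\rho\ge-C$ on $M$.
\end{lemma}
\begin{proof}
Locally, view the traceless tensor $A$ as a section $q$ of a Hermitian line bundle with $|q|=|A|$, and split $\nabla=\nabla'+\nabla''$ by type. The Codazzi and Simons equations give $|\nabla''q|\le C$ and $|\Delta q|\le C\rho^3$. With $b=|\nabla'q|$, it follows that
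\[
\Delta\rho^2\ge2b^2-C\rho^4,\qquad|\nabla\rho^2|^2\le2(\rho^2-1)(b+C)^2 .
\]
Therefore $\Delta\log\rho^2\ge2b^2\rho^{-4}-Cb\rho^{-2}-C\rho^2\ge-C\rho^2$.
\end{proof}

The curvature of $\wh g$ is $\wh K=-\wh\Delta\log\rho+O(1)$. So we can fix $C_0$ such that the measure
\[
\lambda=(\wh\Delta\log\rho+C_0)\,\mu
\]
is nonnegative and dominates $\wh K^-\mu$, where $\wh K^-$ is the negative part of $\wh K$. Its total mass is $C_0|\mu|$. Define the positive function
\[
s(x)=\sup\{t\le1\mid\lambda(\wh B(x,t))\le1\},
\]
which is $1$-Lipschitz for $\wh g$.

\begin{lemma}\label{logcut}
For $t\in(0,\frac12]$ we have $\mu\{s<t\}\le Ct^2|\mu|$. There is a Lipschitz function $f_t\colon M\to[0,1]$ that vanishes on $\{s\le t^2\}$, equals $1$ on $\{s\ge t\}$, and satisfies $\int|\nabla f_t|^2\le C|\mu|/\log(1/t)$.
\end{lemma}
\begin{proof}
Let $P$ be a maximal $2t$-separated subset of $\{s<t\}$. The balls $\wh B(p,t)$, $p\in P$, are disjoint and have $\lambda$-measure greater than $1$. Thus $\#P\le C_0|\mu|$.

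Along a geodesic that minimizes the distance to $P$, the polar area density satisfies $J(\ell)\le\ell+\ell\int_0^\ell\wh K^-J$. Integrating over these geodesics, the set at distance $\ell$ from $P$ has length at most $\ell(2\pi\#P+\lambda(M))$ for almost every $\ell$. Since $\{s<t\}$ lies within distance $2t$ of $P$, the first claim follows.

For the second, take $f_t=\log(s/t^2)/\log(1/t)$ on $\{t^2\le s\le t\}$. By the first claim, the integral of $s^{-2}d\mu$ over this set is at most $C|\mu|\log(1/t)$.
\end{proof}

\section{Isolated sheets.}\label{s3}

\subsection{A distortion estimate.}

The next lemma plays the role of Koebe's distortion theorem, with embeddedness in place of univalence.

\begin{lemma}\label{koebe}
$s\,|\wh\nabla\log\rho|\le C$ on $M$.
\end{lemma}
\begin{proof}
Otherwise there are surfaces $M_n$ and points $x_n\in M_n$ at which the left-hand side diverges. Let $y_n$ maximize $\big(\frac12s(x_n)-\wh d(x_n,\cdot)\big)|\wh\nabla\log\rho|$, and put $\ve_n=|\wh\nabla\log\rho|(y_n)^{-1}$. Then $\ve_n\to0$. Moreover, there are $R_n\to\infty$ such that the ball $\wh B(y_n,R_n\ve_n)$ has $\lambda$-measure at most $1$, and $|\wh\nabla\log\rho|\le2/\ve_n$ on it.

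Let $\ell_n=\ve_nr(y_n)$. Take normal coordinates at $y_n$ in which $T_{y_n}M_n$ is horizontal, divide them by $\ell_n$, and call them $(w,x_3)\in\C\times\R$. On compact sets, the rescaled ambient metric is Euclidean up to an error $O(\ell_n^2)=o(\ve_n)$ in every $C^k$ norm. For fixed $R$, the ratio $\rho/\rho(y_n)$ lies between $e^{-2R}$ and $e^{2R}$ on $\wh B(y_n,R\ve_n)$. So the rescaled second fundamental form is $O(\ve_n)$ there.

By elliptic estimates, a subsequence of the pointed maps $(w,x_3/\ve_n)$ converges smoothly to a map $(w,u)\colon\Sigma\to\C\times\R$. Here $\Sigma$ is connected, $w$ is a local diffeomorphism and $u$ is harmonic. Furthermore,
\[
\rho^2/\rho(y_n)^2\to\rho_\infty^2=c^2+|q|^2,\qquad q=\sqrt8\,u_{ww},\quad c=\lim r(y_n)\in[0,1].
\]
The metric $\rho_\infty^2|dw|^2$ is complete. In this metric, the gradient of $\log\rho_\infty$ has length at most $2$, and length $1$ at the base point. Finally, $\int_\Sigma\Delta\log\rho_\infty\le1$.

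Suppose that $c>0$. The complete metric has finite total curvature, so $\Sigma$ is conformally a closed surface with finitely many punctures \cite{hu}. The holomorphic function $q/c$ is not constant, so it has dense image and covers almost all of the Riemann sphere. But $\int\Delta\log\rho_\infty$ is half of the spherical area it covers, hence at least $2\pi$. This is a contradiction.

Suppose that $c=0$. Up to a constant factor, $z=u_w$ is a local isometry from the complete surface $\Sigma$ to $\C$. Hence it is a diffeomorphism. The function $\log|q|$ is harmonic and nonconstant in $z$, with bounded gradient, so it is affine. Thus $dw=be^{az}dz$ with $ab\ne0$. With $\xi=az$ we obtain, up to additive constants,
\[
w=\frac ba\,e^{\xi},\qquad u=2\operatorname{Re}\Big(\frac b{a^2}(\xi-1)e^{\xi}\Big).
\]
The points $\xi$ and $\xi+2\pi i$ have the same $w$, and their heights differ by $2\operatorname{Re}(2\pi iba^{-2}e^\xi)$. Near a zero of this difference, we get two disjoint domains of $\Sigma$ that are graphs over the same disk, and whose difference changes sign. For $n$ large, the corresponding disjoint domains of $M_n$ intersect in $N$. This contradicts embeddedness.
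\end{proof}

By Lemma~\ref{koebe} there is $c_0>0$ with the following property. If $s(x)\ge t$, then $\rho$ varies by a factor of at most $2$ on $\wh B(x,c_0t)$, and this ball is a small graph over $T_xM$. For fixed $t$, these balls, with the metric $\wh g$ and the ambient metric rescaled by $\rho(x)$, form a smoothly precompact family.

\subsection{The gap to the next sheet.}

Let $\wt M$ be the unit normal bundle of $M$, a double cover to which we lift all of the above. In terms of $\wh g$, the Jacobi operator is $\wh\Delta+V$, where
\[
V=\rho^{-2}\big(|A|^2+\Ric_N(\nu,\nu)\big).
\]
This potential is bounded. Fix $v\in(0,\frac12]$ and $\rho_0\ge1$ such that $V\ge v$ wherever $\rho\ge\rho_0$. If $\Ric_N>0$, we take $\rho_0=1$.

For $x\in\wt M$, let $\tau(x)\in(0,\infty]$ be the first positive time at which the normal geodesic defined by $x$ meets $M$. This function is lower semicontinuous. Let $p_\theta(x,y)$ be the heat kernel of $(\wt M,\wh g)$ at time $\theta$.

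\begin{lemma}\label{gap}
Given $t\in(0,1)$, there are positive numbers $a<c_0t$, $\theta<v/4$, $\eta$, $\delta$ and $C_1$ with the following property. Let $\sigma(x)=\inf_{\wh B(x,\eta)}\tau$, and suppose that $s(x)\ge t$. Then:
\begin{enumerate}
\item $\int_{\wt M-\wh B(x,a)}p_\theta(x,y)\,d\mu(y)\le\theta^2$.
\item If $\rho(x)\sigma(x)\le\delta$, then $\sigma\le C_1\sigma(x)$ on $\wh B(x,a)$.
\item If $\rho(x)\sigma(x)\le\delta$ and $V\ge v$ on $\wh B(x,c_0t)$, then
\[
\int_{\wh B(x,a)}p_\theta(x,y)\,\sigma(y)\,d\mu(y)\le\Big(1-\frac{v\theta}2\Big)\sigma(x).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $D=\wh B(x,c_0t)$, with Dirichlet heat kernel $p^D_\theta$. Choose $a$ small compared with $c_0t$. The geometry of $D$ is uniformly controlled, so the usual local Gaussian estimates apply (see \cite{gr}). For all small $\theta$ they give item~1, and also $p_\theta(x,y)\le(1+\theta^2)p^D_\theta(x,y)$ for $y\in\wh B(x,a)$. Fix such a $\theta$ with $(1+\theta^2)^2e^{-v\theta}<1-v\theta/2$. By continuity and positivity of $p^D_\theta$, we can then fix $\eta<a$ so that
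\begin{equation}\label{kernel}
p_\theta(x,y)\le(1+\theta^2)^2p^D_\theta(x',y)\quad\text{whenever }\wh d(x,x')\le\eta,\ \wh d(x,y)<a .
\end{equation}

We prove items 2 and 3 by compactness. Consider surfaces and points $x_n$ with $s(x_n)\ge t$ and $\rho(x_n)\sigma_n\to0$, where $\sigma_n=\sigma(x_n)$. After passing to a subsequence, the balls $D_n$ and their potentials converge smoothly to a ball $D$, centered at $x$, with potential $V$. We may also assume that $\tau/\sigma_n$ $\Gamma$-converges to a lower semicontinuous function $u\colon D\to[0,\infty]$. This means that $u(y)\le\liminf\tau(y_n)/\sigma_n$ for every sequence $y_n\to y$, and that $u(y)$ is the limit along some such sequence. In particular, $u(x')\le1$ at some $x'$ with $\wh d(x,x')\le\eta$. Also,
\begin{equation}\label{limsup}
\limsup\sigma(y_n)/\sigma_n\le\inf_{\wh B(y,\eta)}u\le u(y)\qquad\text{if }y_n\to y,\ \wh d(x,y)\le a .
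\end{equation}

We claim that $(\wh\Delta+V)u\le0$ in the viscosity sense. Let $\varphi$ be smooth, and suppose that $u-\varphi$ has a strict local minimum equal to $0$ at $y$. Then $\tau/\sigma_n-\varphi$ has a local minimum $c_n\to0$ at points $y_n\to y$. The normal graph of $\sigma_n(\varphi+c_n)$ touches $M_n$ over $y_n$, at positive height. By the definition of $\tau$, the region just below the graph near that point is disjoint from $M_n$. So the upward mean curvature of the graph there is nonpositive. This mean curvature equals
\[
\sigma_n\rho^2\big((\wh\Delta+V)\varphi(y)+o(1)\big),
\]
because $\rho(x_n)\sigma_n\to0$. The claim follows.

For this linear equation, viscosity supersolutions are supersolutions in the sense of potential theory. Hence, if $V\ge v'$ on $D$,
\[
1\ge u(x')\ge e^{v'\theta}\int_Dp_\theta^D(x',y)\,u(y)\,d\mu(y).
\]
First take $v'=-C$. This bounds the average of $u$ over each ball $\wh B(y,\eta)$ with $\wh d(x,y)\le a$, by a constant depending only on $t$. By \eqref{limsup}, item~2 holds for a suitable $C_1$ and all small $\delta$.

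Now take $v'=v$. Item~2 allows us to apply the reverse Fatou lemma. By \eqref{kernel} and \eqref{limsup}, the upper limit of the integral in item~3, divided by $\sigma_n$, is at most $(1+\theta^2)^2e^{-v\theta}$. So item~3 holds for small $\delta$.
\end{proof}

\subsection{Almost every point lies on an isolated sheet.}

\begin{definition}
A point $x\in M$ is {\it $K$-isolated} if $M\cap B(x,r(x)/K)$ is contained in the intrinsic ball of center $x$ and radius $2r(x)/K$, and $|\nabla\log\rho|\le K\rho/10$ on that intrinsic ball.
\end{definition}

We always take $K$ large. Then, for $\ell\le r(x)/K$, the set $M\cap B(x,\ell)$ is an almost flat disk of $\mu$-measure at most $C$, on which $r/r(x)\in[\frac45,\frac65]$. Taking maximal separated subsets gives the following facts.
\begin{description}
\item[(I1)] The $K$-isolated points with $r\ge\ell$ have measure at most $C(K)\ell^{-3}$.
\item[(I2)] The $K$-isolated points in a ball $B(y,\Lambda\ell)$ with $r\ge\ell/\Lambda$ have measure at most $C(K,\Lambda)$.
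\item[(I3)] Any set of $K$-isolated points contains points $x_i$ such that the balls $B_i=B(x_i,\frac{r(x_i)}{10K})$ have overlap at most $C$, and the concentric balls $\frac12B_i$ cover the set. Also $c(K)\le\mu(B_i)\le C$.
\end{description}
For (I3), note that two such balls which meet have comparable radii, since the center of the smaller one lies in the isolated disk of the larger one.

\begin{proposition}\label{isol}
Given $\ve>0$, there are $K$ and $\omega_0$ with the following property. If $\omega(M)\ge\omega_0$, then there is a function $f\colon M\to[0,1]$, $K$-Lipschitz for $\wh g$, such that every point of $\{f>0\}$ is $K$-isolated and
\[
\int(1-f^2)\,d\mu+\int|\nabla f|^2\le\ve|\mu| .
\]
\end{proposition}
\begin{proof}
Let $\ve'>0$, to be chosen at the end. Take $t$ so small that the function $\beta=f_t$ of Lemma~\ref{logcut} satisfies
\begin{equation}\label{beta}
\int(1-\beta)\,d\mu+\int|\nabla\beta|^2\le\ve'|\mu| .
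\end{equation}
If $\Ric_N$ is not positive, multiply $\beta$ by a function of $\rho$ that vanishes for $\rho\le2\rho_0$ and equals $1$ for $\rho\ge4\rho_0$. By Lemma~\ref{koebe}, this changes the integrals in \eqref{beta} by at most $C(t)\Area(M)$. So we can retain \eqref{beta} when $\omega_0$ is large.

Apply Lemma~\ref{gap} with $t^2/2$ in place of $t$. Note that $V\ge v$ on the ball of item~3 whenever $\beta(x)>0$. In $\wt M$, put
\[
U=\{s>t^2/2\},\qquad I=\{x\in U\mid\rho\sigma>\delta\},\qquad\psi=\min\{1,\wh d_U(\cdot,I)/R\}.
\]
Here $\wh d_U$ is the path distance within $U$, and $R=(\ve')^{-1/2}$. The function $F=\beta\psi$ is Lipschitz on $\wt M$ and has energy at most $C\ve'|\mu|$. All three items of Lemma~\ref{gap} hold wherever $F>0$.

At two points where $F>0$ we have
\[
2F(x)F(y)\le F(x)^2\frac{\sigma(y)}{\sigma(x)}+F(y)^2\frac{\sigma(x)}{\sigma(y)} .
\]
Use this inequality, the symmetry of $p_\theta$ and item~3 for the pairs with $\wh d(x,y)<a$. Use item~1 for the other pairs. We obtain
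\[
\iint p_\theta(x,y)F(x)F(y)\,d\mu\,d\mu\le\Big(1-\frac{v\theta}2+\theta^2\Big)\int F^2d\mu .
\]
By the spectral theorem, the left-hand side is at least $\int F^2d\mu-\theta\int|\nabla F|^2$. Since $\theta<v/4$,
\begin{equation}\label{small}
\int F^2d\mu\le\frac4v\int|\nabla F|^2\le C\ve'|\mu| .
\end{equation}
The constant here does not depend on $t$.

Now let $x\in U$ with $\psi(x)<1$. It is joined to a point of $I$ by a chain in $U$ with at most $R/a+1$ steps, each shorter than $a$. By item~2, as long as $\rho\sigma\le\delta$, each step multiplies $\rho\sigma$ by at most $2C_1$. Hence $\rho\sigma(x)\ge\delta'$ for some $\delta'(\ve')>0$.

For $x\in M$ with lifts $x^\pm\in\wt M$, define
\[
f(x)=\beta(x)\big(1-\psi(x^+)\big)\big(1-\psi(x^-)\big).
\]
If $f(x)>0$, then the open normal segments of length $\delta'r(x)$, on both sides of $\wh B(x,\eta)$, miss $M$. Together with Lemma~\ref{koebe}, this shows that $x$ is $K$-isolated for some $K(\ve')$. After increasing $K$, the function $f$ is $K$-Lipschitz. Its energy is at most $C\ve'|\mu|$. By \eqref{beta}, \eqref{small} and Cauchy--Schwarz, $\int(1-f)\,d\mu\le C\sqrt{\ve'}|\mu|$. It remains to take $\ve'$ small.
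\end{proof}

Isolated sheets pack like balls in Euclidean space. This allows us to cut $M$, at small cost, into pieces of bounded size.

\begin{proposition}\label{pieces}
Given $\ve>0$, there are $K$, $J$ and $\omega_0$ with the following property. If $\omega(M)\ge\omega_0$, then $M$ contains at most $J|\mu|$ disjoint, connected open sets $\Omega_\alpha$, carrying compactly supported functions $\varphi_\alpha\colon\Omega_\alpha\to[0,1]$, such that:
\begin{enumerate}
\item Each $\Omega_\alpha$ is a union of at most $J$ disks $M\cap B(x,\frac{r(x)}{10K})$ with $K$-isolated centers, and $\varphi_\alpha$ is $J$-Lipschitz for $\wh g$.
\item The sum $\varphi=\sum\varphi_\alpha$ satisfies $\int(1-\varphi^2)\,d\mu+\int|\nabla\varphi|^2\le\ve|\mu|$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $f$ from Proposition~\ref{isol}, applied with $\ve/4$. Cover $\{f>0\}$ as in (I3), by at most $C(K)|\mu|$ balls $B_i$. By (R4), we can delete $C(K)J^{-1/m}|\mu|$ of them so that each component of the rest has at most $J$ balls.

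Let $\zeta\colon M\to[0,1]$ vanish on $\frac12B_i$ for each deleted ball, equal $1$ outside the deleted balls, and be $C(K)$-Lipschitz for $\wh g$. Then $\varphi=f\zeta$ satisfies item~2 when $J$ is large. Let the $\Omega_\alpha$ be the components of the union of the remaining disks $M\cap B_i$, and let $\varphi_\alpha=\varphi|_{\Omega_\alpha}$.
\end{proof}

\section{The proof of Theorem~\ref{main}.}\label{s4}

By (R2), our task is to bound the area and the total curvature of $M(x)$ on each compact set, for most points $x$. We first show that the curvature can be unbounded only near a countable set. We then deduce the area bound, and finally the total curvature bound.

\subsection{At most one point of infinite concentration.}

Let $X(K,\Lambda,T)$ be the set of $K$-isolated points $x$ with the following property. Writing $r=r(x)$, there are $y,y'\in B(x,\Lambda r)$ with $|y-y'|\ge r/\Lambda$, such that the balls of radius $r/(10m\Lambda)$ about $y$ and $y'$ both have $\mu$-measure at least $T$.

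\begin{lemma}\label{magic}
$\mu(X(K,\Lambda,T))\le C(K,\Lambda)|\mu|/T$.
\end{lemma}
\begin{proof}
Translate the dyadic grid of $\R^m$ by a vector chosen uniformly from a very large dyadic cube. Call a cube of the grid {\it heavy} if its measure is at least $2^{-m}T$, and {\it branching} if it has two heavy children. Heavy cubes cannot be arbitrarily small, and the minimal ones are disjoint. In a forest there are fewer branching vertices than leaves. So there are at most $2^m|\mu|/T$ branching cubes.

Let $x\in X(K,\Lambda,T)$, and let $\ell$ be the power of two in $(\frac{r}{5m\Lambda},\frac{2r}{5m\Lambda}]$. The small balls about $y$ and $y'$ each meet at most $2^m$ cubes of side $\ell$, and no such cube meets both. So there are two distinct heavy cubes of side $\ell$ in $B(x,3\Lambda r)$. With probability at least $\frac12$, this ball lies in one cube of side at most $C(\Lambda)r$. In that case, the smallest cube containing both heavy cubes is branching. Its side is comparable to $r$, and it lies within $C(\Lambda)r$ of $x$.

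By (I2), the points $x$ that lead to a given branching cube have measure at most $C(K,\Lambda)$. The lemma follows by averaging over the translation.
\end{proof}

\begin{lemma}\label{lam}
Given $\ve>0$ and a sequence with $\omega(M_n)\to\infty$, there are sets $Y_n\subset M_n$, with $\mu(M_n-Y_n)\le\ve|\mu|$ for $n$ large, that have the following property. If $x_n\in Y_n$, then $\rho(x_n)\to\infty$. Moreover, every subsequence of $\{M_n(x_n)\}_n$ has a subsequence that converges, with locally bounded curvature, to a minimal lamination of $\R^3-S$, where $S$ is closed and countable.
\end{lemma}
\begin{proof}
By Proposition~\ref{isol}, choose $K$ so that the points which are not $K$-isolated have measure at most $\ve|\mu|/3$. By Lemma~\ref{magic}, choose numbers $T_\Lambda$ so that the union of the sets $X(K,\Lambda,T_\Lambda)$, $\Lambda=1,2,\dots$, has measure at most $\ve|\mu|/3$. By (I1), the $K$-isolated points with $\rho\le|\mu|^{1/4}$ have measure $o(|\mu|)$. Let $Y_n$ be the complement of these three sets.

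Transport the measures $\mu$ to the pictures $M_n(x_n)$. Pass to a subsequence along which the measure of every rational ball converges in $[0,\infty]$. Suppose that two distinct points had infinite limit measure in all of their neighborhoods. Then $x_n$ would belong to $X(K,\Lambda,T_\Lambda)$ for some fixed $\Lambda$ and all large $n$. So there is at most one such point, and away from it the limit measures are locally finite.

Let $S$ be the set of points at which every rational ball containing the point has limit measure at least $\ve_0$. It is closed, and it is locally finite away from at most one point. Now apply (R1).
\end{proof}

\subsection{The area estimate.}

\begin{proposition}\label{area}
Given $\Lambda\ge1$ and $b>0$, there are $\Theta$ and $\omega_0$ such that, if $\omega(M)\ge\omega_0$, then
\[
\mu\big\{x\in M\mid\Area\big(M\cap B(x,\Lambda r(x))\big)>\Theta\,r(x)^2\big\}\le b|\mu| .
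\]
\end{proposition}
\begin{proof}
Suppose not. Then there are surfaces $M_n$ with $\omega(M_n)\to\infty$, and sets $Z_n\subset M_n$ with $\mu(Z_n)>b|\mu|$, on which these area ratios diverge uniformly. We will show that the limit surface then lies on one side of a nearby plane, and that this contradicts Proposition~\ref{pieces}.

\smallskip
\noindent{\it Step 1: choosing a piece.}
Fix $\ve<b/10$, to be chosen below in terms of $b$ and $\Lambda$ only. Apply Proposition~\ref{pieces} and Lemma~\ref{lam} with this $\ve$. Summing over $\alpha$, we have
\[
\sum_\alpha\int_{Z_n\cap Y_n}\varphi_\alpha^2\,d\mu\ge(b-2\ve)|\mu|,\qquad\sum_\alpha\int\varphi_\alpha^2\,d\mu\le|\mu|,\qquad\sum_\alpha\int|\nabla\varphi_\alpha|^2\le\ve|\mu| .
\]
There are at most $J|\mu|$ pieces. So one of them, which we call $(\Omega_n,\varphi_n)$, satisfies
\begin{equation}\label{choice}
\int_{Z_n\cap Y_n}\varphi_n^2\,d\mu\ge\frac b4\int\varphi_n^2\,d\mu+\frac b{4\ve}\int|\nabla\varphi_n|^2+\frac b{4J}.
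\end{equation}

Choose $x_n\in\Omega_n\cap Z_n\cap Y_n$, and pass to the limit lamination of the pictures $M_n(x_n)$. The set $\Omega_n$ is a connected union of boundedly many isolated disks. Hence it subconverges smoothly to an open subset of a leaf $L$, on which $|A|>0$. The functions $\varphi_n$ subconverge uniformly to a Lipschitz function $\varphi$ with compact support in $L$. In the limit, $d\mu=|A|^2d\Area$ and $r=1/|A|$.

Let $Z$ be the set of limit points of $Z_n\cap\operatorname{supp}\varphi_n$. By \eqref{choice} and the lower semicontinuity of energy, $\varphi\not\equiv0$ and
\begin{equation}\label{folner}
\int_Z\varphi^2d\mu\ge\frac b4\int\varphi^2d\mu,\qquad\int|\nabla\varphi|^2\le\frac{4\ve}b\int\varphi^2d\mu .
\end{equation}

\smallskip
\noindent{\it Step 2: planes near $Z$.}
Let $z\in Z$. The areas of the pictures are unbounded in the ball of radius $2\Lambda r(z)$ about $z$. As $S$ is closed and countable, there is a thin closed spherical shell about $z$ that misses $S$, with radii between $2\Lambda r(z)$ and $3\Lambda r(z)$. Apply the first variation formula to the position vector field, cut off in this shell. It shows that the areas in the shell are unbounded as well. By (R3), the closure of some leaf is a plane at distance at most $3\Lambda r(z)$ from $z$.

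The planes obtained in this way are pairwise disjoint and miss $L$, so we may take them to be horizontal. The nonflat leaf $L$ lies in an open halfspace or slab which none of them enters. Let $h_i$, for one or two values of $i$, be the distances to the boundary planes of the largest such region. These are positive harmonic functions on $L$, and
\begin{equation}\label{near}
\min_ih_i\le3\Lambda/|A|\quad\text{on }Z .
\end{equation}

\smallskip
\noindent{\it Step 3: the contradiction.}
Multiply the identity $\Delta\log h_i=-|\nabla\log h_i|^2$ by $\varphi^2$ and integrate by parts. This gives
\[
\int\varphi^2|\nabla\log h_i|^2\le4\int|\nabla\varphi|^2 .
\]
Fix $\gamma\in(0,1)$. By \eqref{near} and \eqref{folner},
\begin{equation}\label{steep}
\int_{Z\cap\{|\nabla x_3|\ge\gamma\}}\varphi^2d\mu\le\frac{C\Lambda^2}{\gamma^2}\,\frac\ve b\int\varphi^2d\mu .
\end{equation}

For the remaining points we use the Gauss map $\nu$. Choose a smooth even function $F\ge0$ on the unit sphere, with mean $\overline F\le C\gamma^2$, such that $F(\nu)\ge1$ wherever $|\nabla x_3|<\gamma$. Let $H$ be an even solution of $\Delta_{\mathbb S^2}H=F-\overline F$. The Gauss map is conformal, so
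\[
\Delta H(\nu)=\tfrac12|A|^2\big(F(\nu)-\overline F\big),\qquad|\nabla H(\nu)|\le C(\gamma)|A| .
\]
Multiplying by $\varphi^2$, integrating by parts and using \eqref{folner}, we get
\begin{equation}\label{flat}
\int_{\{|\nabla x_3|<\gamma\}}\varphi^2d\mu\le\int F(\nu)\varphi^2d\mu\le\Big(C\gamma^2+C(\gamma)\sqrt{\ve/b}\Big)\int\varphi^2d\mu .
\end{equation}
Choose $\gamma$ small in terms of $b$, and then $\ve$ small in terms of $b$, $\gamma$ and $\Lambda$. The sum of \eqref{steep} and \eqref{flat} then contradicts the first inequality in \eqref{folner}.
\end{proof}

\subsection{The total curvature estimate.}

\begin{proposition}\label{total}
Given $\Lambda\ge1$ and $b>0$, there are $T$ and $\omega_0$ such that, if $\omega(M)\ge\omega_0$, then
\[
\mu\big\{x\in M\mid\mu\big(B(x,\Lambda r(x))\big)>T\big\}\le b|\mu| .
\]
\end{proposition}
\begin{proof}
Let $Y$ be the set of $K$-isolated points $x$ such that
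\[
\rho(x)\ge\rho_1,\qquad\Area\big(M\cap B(x,10\Lambda r(x))\big)\le\Theta\,r(x)^2 .
\]
By Propositions~\ref{isol} and~\ref{area} and by (I1), we can fix $K$ and $\Theta$ so that, for every $\rho_1$, we have $\mu(M-Y)\le b|\mu|/2$ once $\omega(M)$ is large.

We claim that, if $\rho_1$ is large, then for every $y\in M$ the set
\[
Y_y=\{x\in Y\mid|x-y|\le3\Lambda r(x)\}
\]
has measure at most $C(K,\Lambda,\Theta)$. Cover $Y_y$ by balls $B_i$ as in (I3). For each $i$,
\begin{equation}\label{cone}
\int_{M\cap B_i}\frac{|(z-y)^\perp|^2}{|z-y|^4}\,d\Area(z)\ge c(K,\Lambda),
\end{equation}
where $\perp$ denotes the component normal to $M$ in $\R^m$. Indeed, otherwise we could rescale and let $\rho_1\to\infty$. We would obtain a nonflat minimal disk in a three-dimensional affine subspace, all of whose tangent planes pass through one point $y$. Differentiating $(z-y)^\perp=0$ gives $A(z-y,\cdot)=0$, which forces such a disk to be flat.

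Choose $x_0\in Y_y$ with $r_0=r(x_0)\ge\frac12\sup_{Y_y}r$. All the $B_i$ lie in $B(y,7\Lambda r_0)\subset B(x_0,10\Lambda r_0)$. The mean curvature of $M$ in $\R^m$ is bounded. So the monotonicity formula \cite[\S17]{si} bounds the integral of the integrand in \eqref{cone} over $M\cap B(y,7\Lambda r_0)$ by $C(\Lambda,\Theta)$. As the $B_i$ have bounded overlap, their number is bounded. This proves the claim.

Now select disjoint balls of measure at least $T$, centered at points $y_j\in M$. At each stage, choose a ball whose radius is less than twice the infimum of the radii still available. The process stops after at most $|\mu|/T$ steps. If $x\in Y$ and $\mu(B(x,\Lambda r(x)))>T$, then this ball meets a selected ball of radius at most $2\Lambda r(x)$. Thus $x\in Y_{y_j}$ for some $j$. Such points therefore have measure at most $C(K,\Lambda,\Theta)|\mu|/T$, which is less than $b|\mu|/2$ for $T$ large.
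\end{proof}

\subsection{Conclusion of the proof.}

By Proposition~\ref{isol} and (I1), there are $K$ and $c'$ such that, for $\omega(M)$ large, every point outside a set of measure $\ve|\mu|/2$ is $K$-isolated and has $\rho\ge c'|\mu|^{1/3}$. For each integer $\Lambda\ge1$, apply Propositions~\ref{area} and~\ref{total} with $b=2^{-\Lambda-2}\ve$. This gives numbers $\Theta_\Lambda$, $T_\Lambda$ and a common threshold $\omega_\Lambda$. Choose $\Lambda_n\to\infty$ so slowly that $\omega(M_n)\ge\omega_\Lambda$ for all $\Lambda\le\Lambda_n$.

Let $G_n$ be the set of $K$-isolated points $x\in M_n$ with $\rho(x)\ge c'|\mu|^{1/3}$ and
\begin{equation}\label{bounds}
\Area\big(M_n\cap B(x,\Lambda r(x))\big)\le\Theta_\Lambda r(x)^2,\qquad\mu\big(B(x,\Lambda r(x))\big)\le T_\Lambda\qquad(\Lambda\le\Lambda_n).
\end{equation}
Items 1 and 2 of the theorem hold.

Let $x_n\in G_n$. By \eqref{bounds} and (R2), the pictures $M_n(x_n)$ subconverge with finite multiplicity to a properly embedded minimal surface $\Sigma$. As $x_n$ is $K$-isolated, the convergence near $\vec0$ is smooth with multiplicity one, and $|A_\Sigma|(\vec0)=1$. In particular, $\Sigma$ has a nonflat component. By the strong halfspace theorem \cite{hm}, $\Sigma$ is connected. So the multiplicity is one everywhere, and the convergence is smooth by (R2). Thus $\Sigma\in\mathcal P$.

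Let $\mathcal K_\ve$ be the set of all limits of pictures at $K$-isolated points that satisfy \eqref{bounds}, over all sequences of surfaces with $\rho(x_n)\to\infty$ and $\Lambda_n\to\infty$. It depends only on $N$ and $\ve$. The preceding paragraph and a diagonal argument show that it is a compact subset of $\mathcal P$. This proves item~3 and completes the proof of Theorem~\ref{main}. \qed

\section{Applications.}\label{s5}

\subsection{The limit random surface.}

The closed subsets of $\R^3$ form a compact metrizable space under local Hausdorff convergence. Let $\mathbb P_n$ be the law of $M_n(x)$ in this space, where $x$ has distribution $\mu/|\mu|$ and the orthonormal frame at $x$ is uniformly distributed. A subsequence of $\{\mathbb P_n\}_n$ converges weakly.

\begin{corollary}\label{law}
Suppose that $\{M_n\}_n$ satisfies {\rm(H1)} or {\rm(H2)}, and that $\mathbb P_n\to\mathbb P$. Then $\mathbb P(\mathcal P)=1$. Furthermore, $\mathbb P$-almost every surface has finite total curvature, is a helicoid, is a Riemann minimal example, or has infinite genus.
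\end{corollary}
\begin{proof}
By Theorem~\ref{main}, every neighborhood of $\mathcal K_\ve$ has $\mathbb P_n$-measure at least $1-\ve$ for $n$ large. Hence $\mathbb P(\mathcal K_\ve)\ge1-\ve$, which gives the first statement.

A surface of genus zero in $\mathcal P$ is a catenoid, a helicoid or a Riemann minimal example \cite{plan}. So it remains to rule out that, with positive probability, $\Sigma$ has infinite total curvature and some fixed genus $h\in(0,\infty)$. Suppose that this happens.

Choose $\Lambda$, $T_0$ and $b>0$ so that, with probability greater than $3b$, such a $\Sigma$ also satisfies
\[
\operatorname{genus}\big(\Sigma\cap B(\vec0,\Lambda/2)\big)=h,\qquad\int_{\Sigma\cap B(\vec0,4\Lambda)}|A|^2<T_0 .
\]
Given $T$, choose $\Lambda'\ge\Lambda$ and a compact set of these surfaces, of probability greater than $2b$, on which $\int_{\Sigma\cap B(\vec0,\Lambda'/2)}|A|^2>T$. Apply Theorem~\ref{main} with $\ve=b$. For $n$ large we obtain a set $X\subset M_n$, with $\mu(X)\ge b|\mu|$, of points whose pictures are smoothly close to members of this compact set. For $x\in X$ and $r=r(x)$, both $M_n\cap B(x,\Lambda r)$ and $M_n\cap B(x,5\Lambda'r)$ have genus $h$. Also
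\[
\mu(B(x,3\Lambda r))\le T_0+1,\qquad\mu(B(x,\Lambda'r))\ge T .
\]

By Vitali's lemma, there are disjoint balls $B(x_j,\Lambda'r_j)$, with $x_j\in X$ and $r_j=r(x_j)$, such that each $B(x,\Lambda'r(x))$, $x\in X$, meets one of them with $r(x)\le2r_j$. There are at most $|\mu|/T$ of these balls. The sets $M_n\cap B(x,\Lambda r(x))$ and $M_n\cap B(x_j,\Lambda r_j)$ both have genus $h$, and both lie in $M_n\cap B(x_j,5\Lambda'r_j)$, which has genus $h$. So they intersect, and $x\in B(x_j,3\Lambda r_j)$. It follows that $b\le(T_0+1)/T$, which is false for $T$ large.
\end{proof}

\subsection{Curvature and index.}

\begin{corollary}\label{curv}
Let $p>2$. There is $c=c(N,p)>0$ such that, if $\{M_n\}_n$ satisfies {\rm(H1)} or {\rm(H2)}, then for $n$ large
\[
\int_{M_n}|A|^p\,d\Area\ge c\,|\chi(M_n)|^{(p+1)/3}.
\]
\end{corollary}
\begin{proof}
Take $\ve=\frac12$ in Theorem~\ref{main}, and integrate $|A|^{p-2}\cdot|A|^2$ over $G_n$.
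\end{proof}

Under (H1), the exponents here and in item~2 of Theorem~\ref{main} are optimal. To see this, shrink an embedded triply periodic minimal surface by the factor $1/k$ and project it to the original flat torus. Then $-\chi$, the area and $\sup|A|$ have orders $k^3$, $k$ and $k$.

The second inequality in the next corollary is the three-dimensional case of a conjecture of Schoen and of Marques and Neves. Special ambient spaces were treated by Ros \cite{ros}, Savo \cite{sa}, and Ambrozio, Carlotto and Sharp \cite{acs}; see also \cite{ma,so1}. We record the corollary because it is immediate from Proposition~\ref{pieces}, and we make no claim of priority for it.

\begin{corollary}\label{index}
Every closed embedded minimal surface $M\subset N$ satisfies
\[
-\chi(M)\le C\big(\Area(M)+\Index(M)\big).
\]
If $\Ric_N>0$, then $-\chi(M)\le C\big(1+\Index(M)\big)$.
\end{corollary}
\begin{proof}
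If $\omega(M)$ is bounded, both statements follow from $-\chi(M)\le C|\mu|$. So assume that $\omega(M)$ is large, and apply Proposition~\ref{pieces} with $\ve=\frac1{10}$.

On each piece, $\rho$ varies by a bounded factor. By (I1), all but boundedly many pieces therefore lie in small balls of $N$ and satisfy $V\ge\frac12$. These pieces are two-sided. The pieces with $\int|\nabla\varphi_\alpha|^2\ge\frac12\int\varphi_\alpha^2d\mu$ contribute at most $|\mu|/5$ to $\int\varphi^2d\mu$. Each remaining piece is unstable and has bounded measure. So there are at least $c|\mu|$ disjoint unstable domains.
\end{proof}

\begin{remark}
Some hypothesis like (H1) or (H2) is needed in Theorem~\ref{main}, since stable surfaces have uniformly bounded curvature whatever their genus. Embeddedness is also needed, as one sees by taking finite covers of a fixed surface.

The proof uses compactness and gives no rate of convergence. It does not show that the limit surfaces have bounded curvature, and it does not determine which probability measures on $\mathcal P$ occur as limits.
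\end{remark}

\end{document}
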